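\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ii}{\mathrm i}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ad}{\operatorname{Ad}}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Free entropy dimension and the first $L^2$-Betti number]{On the free entropy dimension and the first $L^2$-Betti number of II$_1$ factors}
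\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a separable II$_1$ factor which is not strongly $1$-bounded, a generic self-adjoint $n$-tuple has free entropy dimension $n$. This gives the converse of Jung's theorem: free entropy dimension is independent of the generators of a factor exactly when the factor is strongly $1$-bounded. It also shows that every other factor has infinite first $L^2$-Betti number.
\end{abstract}
\maketitle

\section{Introduction}

Connes and Shlyakhtenko \cite{CS} carried Atiyah's $L^2$-Betti numbers \cite{At} over to finite von Neumann algebras and found that the first of them is closely tied to Voiculescu's free entropy dimension $\delta_0$ \cite{V96}. Both quantities were meant to attach a number to a II$_1$ factor. For $\delta_0$, which is defined in terms of generators, this is the \emph{invariance problem}: does the value depend only on the factor? For $\beta_1^{(2)}$ the difficulty is to compute it at all. Thom \cite{Th} described $\beta_1^{(2)}$ by derivations into affiliated operators and proposed a continuous variant. That variant vanishes for free group factors by Alekseev \cite{Al}, and for all finite von Neumann algebras by Popa and Vaes \cite{PV}.

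For free group factors both problems were settled recently. OpenAI \cite{O1} proved that these factors are all isomorphic, so $\delta_0$ is not an invariant of them; see also \cite{Sh2}. Huang, Kudaybergenov, Sukochev and Yan \cite{HKSY} proved that their first $L^2$-Betti number is infinite. They also showed that $\beta_1^{(2)}(M)\in\{0,\infty\}$ for every separable II$_1$ factor, and that the value is $\infty$ whenever some generating tuple has $\delta_0>1$.

In the positive direction, Jung \cite{J2} showed that $\delta_0$ is an invariant of \emph{strongly $1$-bounded} factors. These are the factors whose $1$-bounded entropy $h(M)$, in the sense of Hayes \cite{Ha}, is less than $+\infty$. On the face of it, $h(M)=\infty$ is much weaker than $\delta_0>1$. It only says that certain covering exponents are unbounded as the tuples get longer and the scales get finer, however slowly, while $\delta_0>1$ asks for logarithmic growth for one fixed tuple. The difference has mattered in practice. For property (T) factors, the bound $\delta_0\le1$ was proved in \cite{JS}, and strong $1$-boundedness only much later in \cite{HJK1}.

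Here we show that for factors there is no difference. If $h(M)=\infty$, then for every $n$ a generic self-adjoint $n$-tuple in $M$ has the largest possible free entropy dimension $n$, even in the presence of all of $M$ (Theorem~\ref{thm:generic}). This solves the invariance problem for each separable II$_1$ factor: either the factor is strongly $1$-bounded and $\delta_0$ is constant on its generating tuples, or $\delta_0$ is unbounded on them (Theorem~\ref{thm:invariance}). Together with \cite{HKSY}, it gives $\beta_1^{(2)}(M)=\infty$ in the second case (Theorem~\ref{thm:betti}). Thus vanishing of the first $L^2$-cohomology of a factor implies strong $1$-boundedness. Earlier results of this kind \cite{Sh1,HJK2} concern a dense subalgebra instead and need finite presentation and a determinant condition. We do not use the isomorphism of the free group factors.

The main point is an approximate free analogue of Sinai's factor theorem \cite{Si}. If a factor has enough entropy, then it contains a tuple whose microstates come close to almost every tuple of Gaussian random matrices (Proposition~\ref{prop:sinai}). The proof has three steps. First we show that the entropy of a factor is carried by irreducible microstates, by counting block diagonal matrices in the spirit of \cite{V96}. Next we show that entropy at a fine scale produces a large set of microstates on which one unitary takes almost orthogonal values. This uses long words with letters from a hyperfinite subfactor to magnify small differences, an idea which comes from \cite{Al,PV}. The resulting set may still be very thin. In the last step we add up many such unitaries, rotated by other elements of the factor, and couple the sum to a Gaussian matrix by a Lindeberg-type replacement. Irreducibility lets the rotations keep the contributions of the summands from overlapping, so that their entropies accumulate in a single element.

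\section{Preparatory results}

This section collects the probabilistic tools, the known results we rely on, and the properties of microstates needed later.

\subsection{Notation}
Throughout, $(M,\tau)$ is a II$_1$ factor with separable predual and $R\subset M$ is a hyperfinite II$_1$ subfactor. Let $\F$ be the free group on $g_1,g_2,\dots$ and $\cA$ its full C$^*$-algebra. We fix a homomorphism $\pi\colon\F\to U(M)$ such that $\pi(\F)$ is $\norm{\cdot}_2$-dense in $U(M)$ and $\pi(\F)\cap R$ is dense in $U(R)$. Unitary representations of $\F$ are extended to $\cA$ without change of notation.

We write $\tr$ for the normalized trace and $\norm{\cdot}_p$ for the associated norms, both for complex matrices and for real-linear operators on a Euclidean space. The operator norm is $\norm{\cdot}$. We regard $M_k=M_k(\mathbb C)$ as a Euclidean space of dimension $d=2k^2$ with $\ip{y,z}=\operatorname{Re}\tr(z^*y)$. Tuples carry the square-sum norm.

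A \emph{list} is a finite family in which repetitions are allowed, and $\avg$ is the arithmetic mean. Sampling at random gives the following fact.
\begin{equation}\label{eq:sample}
\parbox{0.85\textwidth}{In a list of vectors of norm at most $r$ in a Hilbert space one can find $m$ entries, possibly repeated, whose mean is within $r/\sqrt m$ of the mean of the list.}
\end{equation}
A Lipschitz function acts on normal matrices with the same Lipschitz constant for $\norm{\cdot}_2$. For $b>0$ let $f_b$ be the nearest-point map $\mathbb R\to[-b,b]$. Then $\norm{y-f_b(y)}_2\le\norm y_4^2/b$ for self-adjoint $y$.

\subsection{Some properties of Gaussian vectors}
We work in a Euclidean space of dimension $d$ with norm $|\cdot|$. A \emph{standard Gaussian} is a centered Gaussian vector $G$ with covariance $1/d$, and $\gamma$ is its law. Thus $\E|QG|^2=\norm Q_2^2$ for every linear operator $Q$. For a random vector we put $\norm X_{L^2}=(\E|X|^2)^{1/2}$.

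\begin{Lemma}\label{lem:few}
Let $G$ be a standard Gaussian and $X$ a random vector on the same probability space which takes at most $e^{\theta d}$ values. Then $\E\ip{G,X}\le\sqrt{2\theta}\,\norm X_{L^2}$.
\end{Lemma}
\begin{proof}
For an event $E$ of probability $p$ and a unit vector $y$, Jensen's inequality gives $\lambda\E[\ip{G,y}\mid E]\le\lambda^2/(2d)+\log(1/p)$ for all $\lambda>0$. Hence $|\E[G\mid E]|^2\le(2/d)\log(1/p)$. Averaging over the level sets of $X$ gives $\norm{\E[G\mid X]}_{L^2}^2\le2\theta$, and we conclude by Cauchy--Schwarz.
\end{proof}

A \emph{$(\theta,\eta)$-code} is a set of $\lfloor e^{\theta d}\rfloor$ unit vectors whose pairwise inner products are at most $\eta$. The next lemma says that a random codeword can be written into a Gaussian by a small displacement which does not change its law.

\begin{Lemma}\label{lem:source}
Let $\theta>0$, $0<\eta<1/2$ and $\alpha=\sqrt{2\theta}$, and let $d$ be large in terms of $\theta$ and $\eta$. For every $(\theta,\eta)$-code $C$ there are a $C$-valued random vector $\xi$ and Lipschitz maps $\Delta_c$, $c\in C$, with the following properties. Let $G,G'$ be standard Gaussians with $G,G',\xi$ independent, and put $\mu_c=\E\Delta_c(G)$ and $D_c=\E\nabla\Delta_c(G)$. Then:
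\begin{enumerate}
\item $G+\Delta_\xi(G)$ is a standard Gaussian;
\item $D_c$ is symmetric, $-1\le D_c\le0$, and $\E(|\mu_\xi|^2+\norm{D_\xi}_2^2)\le\alpha^2$;
\item $(1-\eta)\alpha\le\E\ip{\mu_\xi,\xi}\le\alpha$ and $|\E\tr D_\xi+\theta|\le\eta\alpha^2$;
\item $|\E\ip{Q\mu_\xi,\xi}|\le\norm Q_2$ for every linear operator $Q$;
\item for $0<\rho<1$, the vector $\E[\Delta_\xi(\rho G+\sqrt{1-\rho^2}\,G')\mid\xi,G]$ differs from $\mu_\xi+\rho D_\xi G$ by at most $\rho^2\alpha$ in $L^2$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The convex cones $K_c=\{y:\ip{y,c}=\max_{c'\in C}\ip{y,c'}\}$ partition the space up to a null set. Let $\xi=c$ with probability $\gamma(K_c)$, and let $y\mapsto y+\Delta_c(y)$ be the Brenier map from $\gamma$ to $\gamma(\,\cdot\mid K_c)$. Then (i) holds, and $\Gamma=G+\Delta_\xi(G)$ satisfies $\ip{\Gamma,\xi}=\max_c\ip{\Gamma,c}$.

We use two classical theorems. By Caffarelli's theorem \cite{Ca}, the Brenier map from $\gamma$ to a measure with log-concave density with respect to $\gamma$ is the gradient of a convex function and is $1$-Lipschitz. Hence $D_c$ is symmetric and $-1\le D_c\le0$. By Talagrand's inequality \cite{Ta}, the squared Wasserstein distance of a measure to $\gamma$ is at most $2/d$ times its relative entropy. Hence $\E|\Delta_c(G)|^2\le-(2/d)\log\gamma(K_c)$, and so $\E|\Delta_\xi(G)|^2\le\alpha^2$.

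The Hermite components of $\Delta_c(G)$ of degrees $0$ and $1$ are $\mu_c$ and $D_cG$, which gives (ii). The conditional expectation in (v) multiplies the component of degree $p$ by $\rho^p$, which gives (v). Since $\E[\Gamma\mid\xi]=\mu_\xi$, we have $\E\ip{Q\mu_\xi,\xi}=\E\ip{Q\Gamma,\xi}$, which gives (iv).

Distinct codewords have squared distance at least $2(1-\eta)$. The Sudakov--Fernique inequality \cite[Theorem 7.2.11]{Ve}, applied with independent normal variables of variance $(1-\eta)/d$, yields
\[
\E\ip{\mu_\xi,\xi}=\E\max_c\ip{\Gamma,c}\ge(1-o(1))\sqrt{1-\eta}\;\alpha\ge(1-\eta)\alpha .
\]
The upper bound in (iii) follows from (ii). In particular $\E|\Delta_\xi(G)|^2$ lies between $(1-\eta)^2\alpha^2$ and $\alpha^2$. Finally, $\E|\Gamma|^2=\E|G|^2$ gives $\E\tr D_\xi=\E\ip{G,\Delta_\xi(G)}=-\frac12\E|\Delta_\xi(G)|^2$, which completes (iii).
\end{proof}

We now write many codewords into the same Gaussian. Fix parameters
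\begin{equation}\label{eq:param}
T\ge1,\quad \eta=\frac{e^{-T}}{40T^2},\quad A\ge1,\quad N=\lceil A^2/\eta^2\rceil,\quad 0<\theta\le\frac T{2A},
\end{equation}
and put
\[
\alpha=\sqrt{2\theta},\quad\rho=\sqrt{A/N},\quad t=2A\theta\le T,\quad q=1-\rho^2\theta,\quad c_i=\rho\alpha q^{i-1}.
\]
Consider a process with $N$ steps, adapted to finite $\sigma$-algebras $\cF_0\subset\dots\subset\cF_N\subset\cF$, which starts with the operator $B_0=1$. At step $i$ we are given, $\cF_{i-1}$-measurably, a $(\theta,\eta)$-code and a list $\mathcal W_i$ of orthogonal operators such that
\begin{equation}\label{eq:iso}
Q_i:=\avg_{W\in\mathcal W_i}W^{\mathsf T}B_{i-1}W-\tr B_{i-1}\quad\text{satisfies}\quad\norm{Q_i}_2\le\frac\eta A\norm{B_{i-1}-1}_2+\eta\alpha .
\end{equation}
Conditionally on $\cF_{i-1}$ we draw, independently, a uniform entry $W_i$ of $\mathcal W_i$ and a codeword $\xi_i$ as in Lemma~\ref{lem:source}. These two choices generate $\cF_i$ over $\cF_{i-1}$. We write $\Delta_i,\mu_i,D_i$ for the data attached to $\xi_i$ and set
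\begin{equation}\label{eq:B}
B_i=B_{i-1}(1+\rho^2W_iD_iW_i^{\mathsf T}).
\end{equation}
Every $B_i$ is a contraction by Lemma~\ref{lem:source}(ii). It records how much of the Gaussian is still unused.

\begin{Prop}\label{prop:coupling}
In this situation let $X_1,\dots,X_N$ be $\cF$-measurable unit vectors with $|X_i-W_i\xi_i|\le3\eta$. Let $s=(s_i)$ be independent uniform signs, independent of $\cF$, and put $S=\sum_is_ic_iX_i$. Then there is a standard Gaussian $G$, independent of $\cF_0$, such that
\[
\norm S_{L^2}\le\sqrt t,\qquad\norm{\E[G\mid\cF,s]}_{L^2}\le2\sqrt t,\qquad\E\ip{G,S}\ge\frac t{4T}.
\]
If $t=T$, then also $\E|G-S|^2\le2e^{-T}$. The vector $G$ is a function of $\cF_N$, of $s$ and of additional independent Gaussians.
\end{Prop}
\begin{proof}
Let $G^{(N)},G_1',\dots,G_N'$ be standard Gaussians, independent of each other and of $(\cF,s)$. Put $O_i=s_iW_i$ and define, going backwards,
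\[
G^{(i-1)}=G^{(i)}+\rho\,O_i\Delta_i\big(\rho\,O_i^{\mathsf T}G^{(i)}+\sqrt{1-\rho^2}\,G_i'\big).
\]
We claim that $G^{(i)}$ is a standard Gaussian independent of $(\cF_i,s)$. Assume this for $i$. Then
\[
P=\rho\,O_i^{\mathsf T}G^{(i)}+\sqrt{1-\rho^2}\,G_i',\qquad P'=\sqrt{1-\rho^2}\,O_i^{\mathsf T}G^{(i)}-\rho\,G_i'
\]
are independent standard Gaussians, independent of $(\cF_i,s)$, and
\[
O_i^{\mathsf T}G^{(i-1)}=\rho\,(P+\Delta_i(P))+\sqrt{1-\rho^2}\,P'.
\]
By Lemma~\ref{lem:source}(i), this is a standard Gaussian conditionally on $(\cF_{i-1},W_i,s)$. The claim follows. We take $G=G^{(0)}$.

Let $\mathcal H_i$ be generated by $\cF_i$, $s$ and $G^{(i)}$. By Lemma~\ref{lem:source}(v), up to an error of at most $\rho^3\alpha$ in $L^2$,
\[
\E[G^{(i-1)}\mid\mathcal H_i]=\rho s_iW_i\mu_i+(1+\rho^2W_iD_iW_i^{\mathsf T})G^{(i)}.
\]
The vector $G$ is a function of $\mathcal H_{i-1}$ and of $G_1',\dots,G_{i-1}'$, and the latter are independent of $\mathcal H_{i-1}\vee\mathcal H_i$. Hence $\E[G\mid\mathcal H_i]=\E[\E[G\mid\mathcal H_{i-1}]\mid\mathcal H_i]$. Since the $B_i$ are contractions, induction gives $\E[G\mid\mathcal H_i]=Y_i+B_iG^{(i)}$ up to an error of at most $i\rho^3\alpha$, where
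\[
Y_i=\sum_{l\le i}\rho s_lB_{l-1}W_l\mu_l .
\]
Therefore
\begin{equation}\label{eq:cond}
\norm{\E[G\mid\cF,s]-Y_N}_{L^2}\le N\rho^3\alpha=\rho\sqrt{At}\le\eta\sqrt t .
\end{equation}
Averaging over the signs gives $\norm{Y_N}_{L^2}^2\le N\rho^2\alpha^2=t$ and $\norm S_{L^2}^2=v$, where $v=\sum c_i^2$. Summing the geometric series, we find
\[
t\ge v\ge1-q^{2N}\ge1-e^{-t}\ge t/(2T).
\]
This proves the first two inequalities.

Next we estimate $\beta_i=\tr B_i\in[-1,1]$. By \eqref{eq:B}, the $L^2$-norm of the random variable $\norm{B_i-1}_2$ is at most $N\rho^2\alpha=A\alpha$. So that of $\norm{Q_i}_2$ is at most $2\eta\alpha$. Using Lemma~\ref{lem:source}(ii) and (iii),
\[
\E\beta_i=\E\beta_{i-1}+\rho^2\E[\beta_{i-1}\tr D_i]+\rho^2\E\tr(Q_iD_i)\ge q\,\E\beta_{i-1}-3\eta\rho^2\alpha^2 .
\]
Hence $\E\beta_i\ge q^i-3\eta T$. By Lemma~\ref{lem:source}(iii) and (iv),
\begin{align*}
\E\ip{B_{i-1}W_i\mu_i,X_i}&\ge\E[\beta_{i-1}\ip{\mu_i,\xi_i}]+\E\ip{Q_i\mu_i,\xi_i}-3\eta\alpha\\
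&\ge\alpha(\E\beta_{i-1}-6\eta)\ge\alpha(q^{i-1}-9\eta T).
\end{align*}
The signs remove the cross terms in $\E\ip{Y_N,S}$, and $\sum\rho\alpha c_i\le t$. So $\E\ip{Y_N,S}\ge v-9\eta Tt$, and by \eqref{eq:cond}
\[
\E\ip{G,S}\ge v-10\eta Tt\ge t/(4T).
\]
If $t=T$, then $\E|G-S|^2\le1-v+20\eta T^2\le2e^{-T}$.
\end{proof}

\subsection{Free entropy dimension and $L^2$-Betti numbers}
Let $x\in M_\sa^n$, and let $y$ be another finite self-adjoint tuple in $M$. Fix a norm cutoff larger than the norms of their entries, an order and a tolerance. A \emph{microstate for $x$ in the presence of $y$} is an $n$-tuple of self-adjoint $k\times k$ matrices which extends to a tuple obeying the cutoff and having the moments of $(x,y)$ up to that order and tolerance. Let $K_\eps$ denote the least number of $\eps$-balls covering a set, and put
\[
\mathbb K_\eps(x:M)=\inf\limsup_{k\to\infty}\frac1{k^2}\log K_\eps(\text{microstates}),\qquad\delta_0(x:M)=\limsup_{\eps\to0}\frac{\mathbb K_\eps(x:M)}{|\log\eps|}.
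\]
The infimum is over $y$, the order and the tolerance. With $y$ empty, the same formula gives $\delta_0(x)$ \cite{J1}. Hence
\begin{equation}\label{eq:mono}
\delta_0(x:M)\le\delta_0(x)\le n,\qquad\delta_0(x:M)\le\delta_0(x,y)\quad\text{for every }y.
\end{equation}

We use the description of $1$-bounded entropy by unitary orbits \cite[Appendix A]{Ha}, \cite{HJK1}. For a neighbourhood $\mathcal O$ of $\tau\circ\pi$ in the topology of pointwise convergence on $\F$, let $\Gamma_k(\mathcal O)$ be the set of representations $V\colon\F\to U(k)$ with $\tr\circ V\in\mathcal O$. Put
\[
\varrho_p(V,V')=\min_{U\in U(k)}\max_{i\le p}\norm{V(g_i)-UV'(g_i)U^*}_2,
\]
\[
h_p(\eps)=\inf_{\mathcal O}\limsup_{k\to\infty}\frac1{k^2}\log K_\eps(\Gamma_k(\mathcal O),\varrho_p),\qquad h(M)=\sup_{p,\eps}h_p(\eps).
\]
The centres of the balls may be arbitrary representations. The factor $M$ is \emph{strongly $1$-bounded} if $h(M)<\infty$, which agrees with Jung's definition by \cite{Ha}. A \emph{generating tuple} is a finite self-adjoint tuple generating $M$ as a von Neumann algebra. Such tuples always exist by \cite{O2}, and this is our only use of that paper.

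\begin{Thm}[{\cite[Corollary 3.5]{J2}}]\label{thm:jung}
If $M$ is strongly $1$-bounded, then $\delta_0$ takes the same value on all generating tuples. This value is $1$ if $M$ embeds into an ultrapower of $R$, and $-\infty$ otherwise.
\end{Thm}

Let $\mathcal U$ be the algebra of operators affiliated with $M\mathbin{\bar\otimes}M^\op$. By \cite{Th}, the Connes--Shlyakhtenko number $\beta_1^{(2)}(M)$ is the von Neumann dimension of $H^1(M,\mathcal U)$, the module of all derivations $M\to\mathcal U$ modulo the inner ones.

\begin{Thm}[{\cite[Proposition 6.1]{HKSY}}]\label{thm:hksy}
If $\delta_0(z)>1$ for some generating tuple $z$ of $M$, then $\beta_1^{(2)}(M)=\infty$.
\end{Thm}

\subsection{Families of microstates and their mixing properties}
Fix a free ultrafilter $\omega$ on $\mathbb N$. Limits in $j$ and the phrase ``for almost all $j$'' refer to $\omega$.

\begin{Def}
A \emph{family} $\Omega$ is a sequence of finite nonempty sets $\Omega_j$ of representations $\F\to U(k_j)$, with $k_j\to\infty$, such that
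\[
\lim_j\max_{V\in\Omega_j}|\tr V(g)-\tau(\pi(g))|=0,\qquad g\in\F .
\]
We write $k=k_j$ and $d=2k_j^2$, and put $h(\Omega)=\lim_jd^{-1}\log|\Omega_j|$. The family is called
\begin{enumerate}
\item \emph{separated} if there are $p$ and $\eps>0$ such that $\max_{i\le p}\norm{V(g_i)-V'(g_i)}_2\ge\eps$ for all $j$ and all distinct $V,V'\in\Omega_j$;
\item \emph{pinned} if $\lim_j\max_{V,V'\in\Omega_j}\norm{V(g)-V'(g)}_2=0$ whenever $\pi(g)\in R$;
\item \emph{irreducible} if for every $\eps>0$ there is a list $\mathcal L$ in $\F$ such that, for almost all $j$, all $V\in\Omega_j$ and all $y\in M_k$,
\[
\Big\lVert\avg_{u\in\mathcal L}V(u)yV(u)^*-\tr y\Big\rVert_2\le\eps\norm y .
\]
\end{enumerate}
\end{Def}

These properties pass to \emph{subfamilies}, that is, to sequences of nonempty subsets. For $a\in\cA$, or a tuple $a$, we write $a(\Omega_j)=\{V(a):V\in\Omega_j\}$. Note that $\norm{V(a)}_2\to\norm{\pi(a)}_2$ uniformly in $V\in\Omega_j$.

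Call a list $\Sigma$ in $\F$ \emph{lazy} if it is invariant under inversion and at least half of its entries are the identity. Let $\Sigma^r$ be the list of all products of $r$ entries.

\begin{Lemma}\label{lem:lazy}
Let $V,V_0\colon\F\to U(k)$ be representations, $\Sigma$ a lazy list and $y\in M_k$ a contraction. Then $z=\avg_{w\in\Sigma^r}V(w)yV_0(w)^*$ is a contraction, and $\norm{V(g)z-zV_0(g)}_2^2\le|\Sigma|/r$ for all $g\in\Sigma$.
\end{Lemma}
\begin{proof}
The operator $\Lambda\colon z\mapsto\avg_{g\in\Sigma}V(g)zV_0(g)^*$ on $M_k$ is self-adjoint with $0\le\Lambda\le1$, and $z=\Lambda^ry$. The mean of $\norm{V(g)z-zV_0(g)}_2^2$ over $\Sigma$ is $2\ip{(1-\Lambda)\Lambda^{2r}y,y}\le1/r$.
\end{proof}

\begin{Prop}\label{prop:exist}
If $h(M)=\infty$, then there are separated, pinned, irreducible families $\Omega$ with $h(\Omega)$ arbitrarily large.
\end{Prop}
\begin{proof}
Each function $h_p$ is monotone and less than $+\infty$. So we can choose $p$ and a continuity point $\eps$ of $h_p$ such that $H=h_p(\eps)>0$ is as large as we like. Fix a decreasing base $(\mathcal O_l)$ of neighbourhoods of $\tau\circ\pi$.

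For $0<t\le1/2$, let $\mathcal R_k(t,l)$ be the set of $V\in\Gamma_k(\mathcal O_l)$ for which there is a projection $e$ with $t\le\tr e\le1-t$ and $\norm{[e,V(g_i)]}_2\le1/l$ for $i\le l$. We claim that for some $l=l(t)$ and all large $k$,
\begin{equation}\label{eq:red}
K_\eps(\mathcal R_k(t,l),\varrho_p)\le\exp\big((1-t/2)Hk^2\big).
\end{equation}
By continuity, choose $\eps'<\eps$ and $\mathcal O$ with $K_{\eps'}(\Gamma_k(\mathcal O),\varrho_p)\le\exp((1+t/2)Hk^2)$ for all large $k$. If $l$ is large, every $V\in\mathcal R_k(t,l)$ is within $\eps-\eps'$ of a direct sum $V_1\oplus V_2$ with $V_i\in\Gamma_{k_i}(\mathcal O)$ and $k_i\ge tk$. Indeed, take for $V_1(g_i)$ and $V_2(g_i)$ the unitary parts of the compressions of $V(g_i)$ by $e$ and $1-e$. If this failed for arbitrarily large $l$, we could pass to a matrix ultraproduct. There $e$ commutes with a copy of $M$, and $\tau(e\,\cdot\,)/\tau(e)$ equals $\tau$ on $M$ because $M$ is a factor. The same holds for $1-e$, a contradiction. Covering $V_1$ and $V_2$ separately and using $k_1^2+k_2^2\le(1-t)k^2$, we bound the left side of \eqref{eq:red} by $k\exp((1+t/2)(1-t)Hk^2)$. This proves the claim.

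Put $t_m=1/(m+1)$. For each $j$ choose $l_j\ge\max(j,l(t_1),\dots,l(t_j))$, and then a large $k=k_j\ge j$ with
\[
K_\eps(\Gamma_k(\mathcal O_{l_j}),\varrho_p)\ge\exp((1-t_j/4)Hk^2).
\]
Remove the sets $\mathcal R_k(t_m,l(t_m))$, $m\le j$, from $\Gamma_k(\mathcal O_{l_j})$. By \eqref{eq:red}, if $k_j$ is large enough, the remainder still needs half of this number of balls. Let $\Omega_j$ be a maximal $\eps$-separated subset of the remainder for $\varrho_p$. This is a separated family with $h(\Omega)\ge H/2$.

We check irreducibility. Given $\kappa>0$, there is $l$ such that for $j\ge l$ and $V\in\Omega_j$, every contraction $z$ with $\max_{i\le l}\norm{[z,V(g_i)]}_2\le1/l$ satisfies $\norm{z-\tr z}_2\le\kappa$. Otherwise an ultraproduct of counterexamples would have a nontrivial projection in its commutant. Lifting it to projections would place some $V\in\Omega_j$ in $\mathcal R_k(t_m,l(t_m))$ with $m\le j$, which is excluded. Now Lemma~\ref{lem:lazy}, with $V_0=V$, a lazy list $\Sigma$ containing $g_1,\dots,g_l$ and $r\ge l^2|\Sigma|$, shows that $\mathcal L=\Sigma^r$ works for $\kappa$.

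Finally, enumerate $\{g\in\F:\pi(g)\in R\}$ as $b_1,b_2,\dots$ and fix $V_0\in\Omega_j$. Replace each $V\in\Omega_j$ by a unitary conjugate minimizing $\sum_i2^{-i}\norm{V(b_i)-V_0(b_i)}_2$. Any two unital embeddings of $R$ into a matrix ultraproduct are unitarily conjugate, so these minima tend to $0$ uniformly. The new family is pinned, and the other properties are unaffected.
\end{proof}

Irreducibility also lets us average operators acting on $M_k$. A \emph{rotation} is a quadruple $W=(\lambda,u,v,\sharp)$ with $\lambda\in\{1,\ii\}$, $u,v\in\F$, and $\sharp$ either the identity or the adjoint. For a representation $V$ it defines the orthogonal operator $W_V(y)=\lambda V(u)y^\sharp V(v)$ on $M_k$.

\begin{Lemma}\label{lem:rot}
Let $\Omega$ be irreducible and $\eps>0$. There is a list $\mathcal W$ of rotations such that, for almost all $j$, all $V\in\Omega_j$ and every real-linear contraction $B$ of $M_k$,
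\[
\Big\lVert\avg_{W\in\mathcal W}W_V^{\mathsf T}BW_V-\tr B\Big\rVert_2\le\eps .
\]
\end{Lemma}
\begin{proof}
Let $\mathcal L$ be the list given by irreducibility for $\kappa\in(0,1)$, and put $\Psi=\avg_{u\in\mathcal L}\Ad V(u)$. Cutting the singular values of $\zeta\in M_k$ at $\kappa^{-1/2}$ gives
\begin{equation}\label{eq:L4}
\norm{\Psi(\zeta)-\tr\zeta}_2\le\sqrt\kappa\,(1+\norm\zeta_4^2).
\end{equation}
Let $\mathcal W$ consist of all rotations with $u^{-1},v\in\mathcal L$. Averaging over $\lambda$ replaces $B$ by its complex-linear part $Q$, a contraction with the same real trace. We view $Q$ as an element of $M_k\otimes M_k^\op$ and write $Q=\sum_aq_a\otimes e_a$ with $(e_a)$ an orthonormal basis. Then $\sum q_a^*q_a\le1$ and $\sum q_aq_a^*\le1$. For $\zeta=\sum_a\gamma_aq_a$ with independent complex normal coefficients of variance one,
\[
\E\norm\zeta_4^4=\tr\Big(\big(\textstyle\sum q_a^*q_a\big)^2\Big)+\tr\Big(\big(\sum q_aq_a^*\big)^2\Big)\le2 .
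\]
So \eqref{eq:L4} gives
\[
\norm{(\Psi\otimes\mathrm{id})Q-(\tr\otimes\,\mathrm{id})Q}_2=\big(\E\norm{\Psi(\zeta)-\tr\zeta}_2^2\big)^{1/2}\le3\sqrt\kappa .
\]
This is the effect of averaging over $u$. Averaging over $v$ then brings us within $4\sqrt\kappa$ of the complex trace of $Q$. Averaging over $\sharp$ replaces this scalar by its real part $\tr B$. It remains to take $\kappa$ small.
\end{proof}

\subsection{Codes and covering numbers}
Fix $0<\eta<1/2$. For $w\in\F$, a subset of $\Omega_j$ is a \emph{$w$-code} if $\ip{V(w),V'(w)}\le\eta$ for any two distinct elements $V,V'$ of it. Put
\[
\varphi(\Omega)=\sup_{w\in\F}\ \lim_j\frac1d\log\big(\text{largest size of a $w$-code in }\Omega_j\big).
\]
This quantity does not increase on passing to a subfamily, and $\varphi(\Omega)\le\log3<2$ by comparing volumes. We shall show that it controls covering numbers at every scale, up to a factor which does not depend on $\Omega$. The first step determines finitely many unitaries on a corner of definite size.

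\begin{Lemma}\label{lem:corner}
For $m\in\mathbb N$ and $\eps>0$ there is $K=K(m,\eps)$ with the following property. Let $\Omega$ be pinned, $\sigma>\varphi(\Omega)$ and $u_1,\dots,u_m\in\F$. Then there is a subfamily $\Omega'$ with $h(\Omega')\ge h(\Omega)-K\sigma$ such that, for almost all $j$, some positive contraction $p\in M_k$ with $\tr p\ge\eta^4/4$ satisfies
\[
\norm{(V(u_i)-V'(u_i))p}_2\le\eps,\qquad\norm{V(u_i)pV(u_i)^*-p}_2\le\eps
\]
for all $V,V'\in\Omega'_j$ and $i\le m$.
\end{Lemma}
\begin{proof}
Choose $r$ such that $\kappa=((4m+8)/r)^{1/2}\le\min(1,\eps/42)$, and $\nu>0$ with $(3/\kappa)^\nu\le e^\sigma$. For $b_1,b_2\in\F$ consider the positive operator
\[
L_V=4-\sum_{i=1,2}\big(\Ad V(b_i)+\Ad V(b_i)^*\big)
\]
on $M_k$. It satisfies $\ip{L_Vz,z}=\sum_i\norm{[V(b_i),z]}_2^2$. Its moments are linear combinations of the numbers $|\tr V(w)|^2$, with $w$ a word in $b_1,b_2$. For two free Haar unitaries the corresponding spectral measure is supported in $[4-2\sqrt3,\infty)$ \cite{Ke}, and $4-2\sqrt3>1/2$. Such a pair can be approximated in distribution by matrices \cite{V91}, hence inside $R$. We can therefore choose $b_1,b_2$ with $\pi(b_i)\in R$ such that, for almost all $j$ and all $V\in\Omega_j$, the spectral subspace $E_V$ of $L_V$ for $[0,1/2]$ has dimension at most $\nu d$.

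Let $\Sigma$ be the lazy list of length $4m+8$ made of the $u_i^{\pm1}$, the $b_i^{\pm1}$ and copies of the identity. We treat the words $w\in\Sigma^r$ one after another. A maximal $w$-code in the current subset of $\Omega_j$ has at most $e^{\sigma d}$ elements. By maximality, for one of its elements $V_w$, at least a fraction $e^{-\sigma d}$ of the current subset satisfies $\ip{V(w),V_w(w)}>\eta$. We keep only these $V$.

On the final subset, the mean of $V(w)$ has norm at least $\eta$ for every $w\in\Sigma^r$. Hence the mean of $\ip{V(w),V'(w)}$ over $V$, $V'$ and $w$ is at least $\eta^2$. So there is $V_0$ in this subset such that a fraction at least $\eta^2/2$ of its elements $V$ satisfy
\[
\ip{z_V,1}\ge\eta^2/2,\qquad\text{where }z_V=\avg_{w\in\Sigma^r}V(w)V_0(w)^*.
\]
Again we keep only these $V$. By Lemma~\ref{lem:lazy}, $\norm{V(g)z_V-z_VV_0(g)}_2\le\kappa$ for $g\in\Sigma$.

Since $\Omega$ is pinned, $\norm{[V_0(b_i),z_V]}_2\le2\kappa$ for almost all $j$. Thus $z_V$ is within $4\kappa$ of the unit ball of $E_{V_0}$, which is covered by $(3/\kappa)^{\nu d}\le e^{\sigma d}$ balls of radius $\kappa$. Keeping a further fraction $e^{-\sigma d}$, we obtain a set $\Omega_j'$ on which all $z_V$ are within $10\kappa$ of one of them, say $z$. Then $\norm{V(g)z-zV_0(g)}_2\le21\kappa$ for $V\in\Omega_j'$ and $g\in\Sigma$. The element $p=zz^*$ has the required properties, with $K=(4m+8)^r+1$.
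\end{proof}

\begin{Prop}\label{prop:cover}
For every $\delta>0$ there is a constant $K(\delta)\ge1$, depending only on $\delta$ and $\eta$, with the following property. Let $\Omega$ be pinned and irreducible, $\sigma>\varphi(\Omega)$, and let $u\in\cA$ be unitary. Then for almost all $j$ the set $\Omega_j$ can be partitioned into at most $e^{K(\delta)\sigma d}$ cells on each of which $V\mapsto V(u)$ has diameter at most $\delta$.
\end{Prop}
\begin{proof}
Since $\pi(\F)$ is dense in $U(M)$, it suffices to treat $u\in\F$. It is then enough to find a constant $K'$ such that every subfamily $\Omega^0$ has a subfamily $\Omega'$ with $h(\Omega')\ge h(\Omega^0)-K'\sigma$ on which $V(u)$ has diameter less than $\delta/2$. Indeed, let $\Omega^0_j$ be maximal among the subsets whose values at $u$ are $\delta/2$-separated. Then $\Omega'_j$ is a single point, so $h(\Omega^0)\le K'\sigma$, and $K(\delta)=K'+1$ works.

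Fix $r$ with $16\eta^{-4}r^{-1/2}<\delta/2$ and put $m=64r^2$. We construct subfamilies $\Omega^0\supset\Omega^1\supset\dots\supset\Omega^r$ and positive contractions $p_1,\dots,p_r$. Write $P_l=p_1+\dots+p_l$ and $P_0=0$.

By irreducibility and \eqref{eq:sample}, for each $V\in\Omega_j^{l-1}$ there are $v_1,\dots,v_m$ in a fixed finite subset of $\F$ with
\[
\Big\lVert\avg_{i\le m}V(v_i)^*P_{l-1}V(v_i)-\tr P_{l-1}\Big\rVert_2\le\frac14 .
\]
There are only finitely many choices. Passing to a subfamily with the same value of $h$, we may assume that the $v_i$ depend neither on $V$ nor on $j$. Apply Lemma~\ref{lem:corner} to $u,v_1,\dots,v_m$ with $\eps=1/(4r)$. This gives $\Omega^l$ and $p_l$.

For $V\in\Omega^l_j$, the element $p_l$ is $\eps$-invariant under each $\Ad V(v_i)$, and $\norm{P_{l-1}}\le r$. Hence $|\tr(p_lP_{l-1})-\tr p_l\tr P_{l-1}|\le1/2$. By induction, $\norm{P_r-\tr P_r}_2^2\le2r$. For $V,V'\in\Omega_j^r$ and $y=V(u)-V'(u)$ we get
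\[
\frac{r\eta^4}4\norm y_2\le\tr(P_r)\norm y_2\le\norm{yP_r}_2+2\norm{P_r-\tr P_r}_2\le\frac14+2\sqrt{2r}\le4\sqrt r .
\]
So $\norm y_2<\delta/2$, and $K'=rK(m+1,1/(4r))$ works.
\end{proof}

\section{Gaussian microstates}

A \emph{GUE matrix} is a standard Gaussian in the Euclidean space of self-adjoint $k\times k$ matrices. If $G$ is a standard Gaussian in $M_k$, then $\sqrt2\operatorname{Re}G$ is a GUE matrix. We write $Z$ for an $n$-tuple of independent GUE matrices of size $k$.

\begin{Prop}\label{prop:sinai}
For every $n\in\mathbb N$ and $\delta>0$ there is a constant $C=C(n,\delta)$, independent of $M$, with the following property. If $\Omega$ is a separated, pinned, irreducible family with $h(\Omega)\ge C$, then there is $a\in\cA_\sa^n$ with entries of norm at most $2$ such that
\[
\lim_j\E\dist\big(Z,a(\Omega_j)\big)\le\delta .
\]
\end{Prop}
\begin{proof}
We first fix the constants. Choose $T\ge1$ with $2\sqrt n\,e^{-T/2}\le\delta$, and let $\eta$ be as in \eqref{eq:param}. This $\eta$ is used to define $\varphi$. With $K(\cdot)$ from Proposition~\ref{prop:cover}, put
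\[
b=80T,\qquad K_0=2K\big(1/(2b^2)\big),\qquad K_1=2K(\eta),\qquad A=10^4T^2K_0 .
\]
Let $N$ be as in \eqref{eq:param}, and put $K_2=nN(2N+2)K_1$ and $C=4K_2+1$.

\smallskip
\emph{Step 1: passing to a stable subfamily.} Suppose that $\Omega$ has a subfamily $\Omega'$ with
\begin{equation}\label{eq:unstable}
h(\Omega')\ge h(\Omega)-K_2\varphi(\Omega),\qquad\varphi(\Omega')\le\varphi(\Omega)/2 .
\end{equation}
Then we replace $\Omega$ by $\Omega'$ and repeat. Since $\varphi<2$, the total loss in $h$ is at most $4K_2$, so all these families have $h\ge1$. Apply Proposition~\ref{prop:cover} to the finitely many generators which witness that $\Omega$ is separated. It shows that $\varphi$ is bounded below by a positive number on subfamilies with $h\ge1$. So the procedure stops.

We may therefore assume that $\sigma:=\varphi(\Omega)>0$ and that no subfamily satisfies \eqref{eq:unstable}. Call a subset of $\Omega_j$ \emph{large} if it has at least $e^{-K_2\sigma d}|\Omega_j|$ elements. There is a finite set $F\subset\F$ such that, for almost all $j$,
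\begin{equation}\label{eq:large}
\text{every large subset contains a $w$-code of size at least $e^{\sigma d/4}$ for some $w\in F$.}
\end{equation}
Otherwise, exhausting $\F$ by finite sets and choosing counterexamples diagonally, we would get a subfamily of large subsets with $\varphi\le\sigma/4$. It would satisfy \eqref{eq:unstable}.

Put $\theta=\min(\sigma/4,T/(2A))$, and define $\alpha,\rho,t,c_i$ as after \eqref{eq:param}. Let $\mathcal W$ be the list of rotations given by Lemma~\ref{lem:rot} for $\eps=\eta\alpha$. For each $g$ which belongs to $F$ or occurs in a rotation from $\mathcal W$, fix a partition of $\Omega_j$ into at most $e^{K_1\sigma d}$ \emph{$g$-cells} on which $V(g)$ has diameter at most $\eta$. None of $F$, $\mathcal W$, $\theta$ depends on $j$. From now on $j$ is such that the finitely many statements valid for almost all $j$ hold.

\smallskip
\emph{Step 2: the process.} We run the process of Proposition~\ref{prop:coupling} in $M_k$, keeping track of a decreasing random subset of $\Omega_j$, initially all of $\Omega_j$. Suppose that before step $i$ the subset is $\Theta$ and the contraction is $B=B_{i-1}$.

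Apply Lemma~\ref{lem:rot}, and then \eqref{eq:sample} to the operators $W_V^{\mathsf T}(B-1)W_V$. For each $V\in\Theta$ this gives $N$ rotations from $\mathcal W$ whose operators $W_V$ satisfy \eqref{eq:iso}. Keep the $V$ with the most frequent choice of these rotations. Among them, keep a largest subset $\Theta'$ which lies in a single $g$-cell for each of the $2N$ group elements $g$ occurring in the chosen rotations. Fix $V_1\in\Theta'$, and let $\mathcal W_i$ be the list of the $N$ operators $W_{V_1}$.

Call $V\in\Theta'$ \emph{good} if, for every $w\in F$, its $w$-cell contains at least $e^{-K_1\sigma d}|\Theta'|/(2|F|)$ elements of $\Theta'$. At least half of $\Theta'$ is good. We check below that the good elements form a large set. By \eqref{eq:large}, there are $w_i\in F$ and $\lfloor e^{\theta d}\rfloor$ good elements whose values at $w_i$ form a $(\theta,\eta)$-code. This is the code for step $i$.

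Now draw $W_i$ and $\xi_i$, and define $B_i$ by \eqref{eq:B}. The new subset is the intersection of $\Theta'$ with the $w_i$-cell of the good element which gave $\xi_i$. All choices other than the two random draws are made by a fixed rule.

One step divides the cardinality by at most
\[
2|F|\,|\mathcal W|^Ne^{(2N+1)K_1\sigma d}\le e^{(2N+2)K_1\sigma d}.
\]
By the choice of $K_2$, all sets which occur during $nN$ steps, including the sets of good elements, are therefore large. We run $n$ consecutive blocks of $N$ steps, resetting the contraction to $1$ at the start of each block. At the end we pick an element $V$ of the last subset, and let $\cF$ be generated by all the draws.

If the rotation drawn at step $i$ is $(\lambda_i,u_i,v_i,\sharp_i)$, put
\[
X_i=\lambda_iV(u_i)V(w_i)^{\sharp_i}V(v_i).
\]
This is a unitary matrix. Since $V$ lies in all the cells selected at step $i$, we have $\norm{X_i-W_i\xi_i}_2\le3\eta$. So Proposition~\ref{prop:coupling} applies to each block, with separate signs and auxiliary Gaussians. It yields sums $S_1,\dots,S_n$ and standard Gaussians $G_1,\dots,G_n$. The $G_l$ are independent, because each is independent of everything that precedes its block. Moreover, $S_l=V(y_l)$ for a random element $y_l$ of a finite set $\mathcal S\subset\mathbb C\F$ which does not depend on $j$.

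\smallskip
\emph{Step 3: we have $t=T$.} Suppose not. Then $\theta=\sigma/4$ and $t=A\sigma/2$. Put $X=S_1/\sqrt t$. Expanding and averaging over the signs gives $\E\norm X_4^4\le3$. Hence
\[
X'=f_b(\operatorname{Re}X)+\ii f_b(\operatorname{Im}X)\quad\text{satisfies}\quad\norm{X-X'}_{L^2}\le3/b .
\]
The real and imaginary parts of $X'/b$ are the values of $V$ on self-adjoint contractions $y$ from a fixed finite subset of $\cA$. Apply Proposition~\ref{prop:cover} to the unitaries $e^{\ii y}$, and use that $e^{\ii r}\mapsto r$ is $2$-Lipschitz for $r\in[-1,1]$. We obtain an $(\cF,s)$-measurable random matrix $X''$ with $\norm{X'-X''}_2\le2/b$ which takes at most $|\mathcal S|e^{2K_0\sigma d}\le e^{3K_0\sigma d}$ values. In particular $\norm{X-X''}_{L^2}\le5/b$ and $\norm{X''}_{L^2}\le2$. Proposition~\ref{prop:coupling} gives
\[
\E\ip{G_1,X''}\ge\frac{\sqrt t}{4T}-2\sqrt t\cdot\frac5b=\frac{\sqrt t}{8T},
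\]
while Lemma~\ref{lem:few} gives $\E\ip{G_1,X''}\le2\sqrt{6K_0\sigma}$. So $A\sigma/2=t\le1536\,T^2K_0\sigma$, contrary to the choice of $A$.

\smallskip
\emph{Step 4: conclusion.} We now have $\E\norm{G_l-V(y_l)}_2^2\le2e^{-T}$ for every $l$. Put $Z_l=\sqrt2\operatorname{Re}G_l$ and $a_l=f_2(\sqrt2\operatorname{Re}y_l)\in\cA$. By Wigner's theorem, $\norm{Z_l-f_2(Z_l)}_{L^2}\to0$. Therefore
\[
\E\min_a\dist\big(Z,a(\Omega_j)\big)\le2\sqrt n\,e^{-T/2}+o(1)\le\delta+o(1),
\]
where $a$ ranges over a finite set of tuples which does not depend on $j$. Each of these distances is a $1$-Lipschitz function of $Z$, so its variance is at most $k^{-2}$ by the Gaussian Poincar\'e inequality. Hence the minimum and the expectation can be interchanged up to $o(1)$. One tuple $a$ attains the resulting minimum for almost all $j$, and it has the required property.
\end{proof}

\begin{Thm}\label{thm:generic}
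Let $M$ be a $\mathrm{II}_1$ factor with separable predual which is not strongly $1$-bounded, and let $n\ge1$. Then
\[
\delta_0(x:M)=\delta_0(x)=n
\]
for all $x$ in a dense $G_\delta$ subset of $M_\sa^n$ with the operator norm.
\end{Thm}
\begin{proof}
For $l\in\mathbb N$, let $\mathcal D_l$ be the norm interior of the set of $x$ such that $\mathbb K_\eps(x:M)\ge(n-1/l)|\log\eps|$ for some $\eps<1/l$. By \eqref{eq:mono} and Baire's theorem, it suffices to show that every $\mathcal D_l$ is dense.

Fix $x\in M_\sa^n$ and $0<c<1$. Choose $\delta>0$ so small that $\eps=c\delta/4$ satisfies
\[
\eps<1/l,\qquad n\log\frac1{8\delta}\ge\Big(n-\frac1l\Big)|\log\eps| .
\]
By Kaplansky's theorem there is $y\in\cA_\sa^n$ with $\norm{\pi(y)-x}_2<\eps$. A ball of fixed radius in $M_k^n$ can be cut into $e^{O(d)}$ sets of diameter at most $\eps$. So Proposition~\ref{prop:exist}, followed by passage to a subfamily, provides a separated, pinned, irreducible family $\Omega$ with $h(\Omega)\ge C(n,\delta)$ such that $y(\Omega_j)$ has diameter at most $\eps$. Let $a$ be given by Proposition~\ref{prop:sinai}.

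For almost all $j$, the tuple $Z$ is within $3\delta$ of $a(\Omega_j)$ with probability at least $1/2$. The density of $Z$ is at most $(k^2/2\pi)^{nk^2/2}$, so a ball of radius $r$ has probability at most $(2r)^{nk^2}$. Consequently
\[
K_{3\eps}\big((y+ca)(\Omega_j)\big)\ge K_\delta\big(a(\Omega_j)\big)\ge\tfrac12(8\delta)^{-nk^2}.
\]

Now let $x'\in M_\sa^n$ satisfy $\norm{x'-\pi(y+ca)}_2<\eps$, and fix an auxiliary tuple, an order and a tolerance. Using Kaplansky's theorem again, approximate $x'$ and the auxiliary tuple closely in $\norm{\cdot}_2$ by images of self-adjoint tuples from $\cA$, without increasing norms. Let $y'$ be the tuple used for $x'$. For almost all $j$, every $V(y')$ with $V\in\Omega_j$ is a microstate for $x'$ in the presence of the auxiliary tuple, and $\norm{V(y')-V(y+ca)}_2<2\eps$. It follows that
\[
\mathbb K_\eps(x':M)\ge n\log\frac1{8\delta}\ge\Big(n-\frac1l\Big)|\log\eps| .
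\]
The tuples $x'$ in question form a neighbourhood of $x+c\pi(a)$, so this point lies in $\mathcal D_l$. Each entry of $c\pi(a)$ has norm at most $2c$, and $c$ was arbitrary.
\end{proof}

This solves the invariance problem for every factor.

\begin{Thm}\label{thm:invariance}
For a $\mathrm{II}_1$ factor $M$ with separable predual, the following are equivalent:
\begin{enumerate}
\item $M$ is strongly $1$-bounded;
\item $\delta_0$ takes the same value on all generating tuples of $M$;
\item $\delta_0(z)\le1$ for every generating tuple $z$ of $M$;
\item $\delta_0$ is bounded above on the generating tuples of $M$.
\end{enumerate}
\end{Thm}
\begin{proof}
By Theorem~\ref{thm:jung}, (i) implies (ii) and (iii). Each of these implies (iv), since the free entropy dimension of a tuple is at most its length. Suppose that (i) fails, and let $z$ be a generating tuple. For any $n$, choose $x$ as in Theorem~\ref{thm:generic}. Then $(x,z)$ generates $M$, and $\delta_0(x,z)\ge n$ by \eqref{eq:mono}. So (iv) fails.
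\end{proof}

For example, the bound of \cite{JS} for property (T) factors now implies their strong $1$-boundedness, which was proved directly in \cite{HJK1}. We also obtain the announced computation of $L^2$-Betti numbers.

\begin{Thm}\label{thm:betti}
Let $M$ be a $\mathrm{II}_1$ factor with separable predual. If $M$ is not strongly $1$-bounded, then $\beta_1^{(2)}(M)=\infty$. In particular, if every derivation $M\to\mathcal U$ is inner, then $M$ is strongly $1$-bounded.
\end{Thm}
\begin{proof}
Theorem~\ref{thm:invariance} provides a generating tuple with $\delta_0>1$, and Theorem~\ref{thm:hksy} applies.
\end{proof}

By \cite{PV}, the outer derivations on these factors are all discontinuous from the norm topology to the measure topology. Our method gives no information about the $L^2$-cohomology of strongly $1$-bounded factors, so the converse of Theorem~\ref{thm:betti} remains to be decided.

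\subsection*{Question} Does $\beta_1^{(2)}(M)$ vanish for every strongly $1$-bounded II$_1$ factor $M$ with separable predual which embeds into an ultrapower of $R$?

\end{document}
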